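\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Hearing the shortest closed geodesic]{One can hear the shortest closed geodesic on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length of the shortest closed geodesic is a spectral invariant of closed Riemannian surfaces: it is always the first positive singularity of the wave trace. Nothing is assumed about the topology, the curvature, or the non-degeneracy or number of the shortest geodesics. We prove the same for the shortest closed billiard trajectory in a smooth strictly convex planar domain with the Dirichlet, Neumann, or Robin boundary condition. As applications, one can hear the Birkhoff width of a positively curved sphere, and one can hear whether a convex drum has constant width.
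\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The Laplace spectrum of a compact surface does not determine the surface, but it does determine some of its geometry. The area was the first such spectral invariant to be found. It was followed by the length of the boundary and, in the smooth case, by the Euler characteristic \cite{Kac,McS}. The search for further geometric invariants is the motivation of Nursultanov, Rowlett, and Sher \cite{NRS}. They computed the contribution of vertices to the heat trace and deduced that, under an inequality between Euler characteristics, vertices can be heard; see also \cite{LR,Uca,LS}.

All of these invariants come from the expansion of the heat trace as $t\to0$, and so they are local. They give no access to a quantity as basic as the length of the shortest closed geodesic. For instance, all flat tori of a given area have the same expansion. The usual source of global information is the \emph{wave trace}
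\[
W(t)=\sum_j\cos\big(t\sqrt{\lambda_j}\big),
\]
where $\lambda_j\geq0$ are the eigenvalues of the Laplacian $\Delta$. By the Poisson relation \cite{CdV,Cha,DG}, on a closed manifold $W$ is smooth at every $t>0$ which is not the length of a closed geodesic. On a strictly convex planar domain the same holds with closed billiard trajectories and multiples of the boundary in place of closed geodesics \cite{AM,GM,PS}.

The converse holds when the closed geodesics are non-degenerate and have distinct lengths \cite{CdV,DG,GM}. This condition is generic, but it is not known to pass from a surface to an isospectral one, and without it two difficulties arise. Degenerate geodesics contribute oscillatory integrals which need not have any asymptotic expansion. Moreover, geodesics of equal length whose Morse indices differ by two contribute with opposite signs. Koval and Vig \cite{KV} have used such cancellations to make the wave trace of a strictly convex domain as many times differentiable as one likes at a point of the length spectrum.

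Cancellation has been excluded in special geometries. These include hyperbolic surfaces and, more generally, negatively curved manifolds \cite{Hub,CdV}, as well as many compact Lie groups \cite{Sut}. For particular orbits it has been excluded in convex domains under a non-coincidence condition \cite{MM}, in nearly circular domains \cite{HZ22}, in trapezoids \cite{HLR}, and on tori close to a generic Liouville torus \cite{HKLV}. We refer to \cite{Zel} for a survey. To our knowledge, it was not known whether even the first element of the length spectrum is a spectral invariant of closed surfaces, or of convex planar domains. We prove that it is.

\begin{definition}\label{d:setting}
A \emph{closed surface} is a compact connected smooth Riemannian surface $M$ without boundary, orientable or not. We write $\ell=\ell(M)$ for the least length of a non-constant closed geodesic, contractible or not.

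A \emph{convex drum} is a bounded convex domain $\Omega\subset\R^2$ whose boundary is smooth and has positive curvature, together with either the Dirichlet condition or the Robin condition $\pa_\nu u+\kappa u=0$. Here $\nu$ is the outward normal and $\kappa\geq0$ is smooth, so that the Neumann condition is included. We write $\ell=\ell(\Omega)$ for the least length of a closed billiard trajectory.
\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
Let $W$ be the wave trace of a closed surface or of a convex drum. Then $W$ is smooth on $(0,\ell)$, and there is no $s>-1/2$ for which $W$ belongs to the Sobolev space $H^s$ near $\ell$. In particular,
\[
\ell=\min\big(\operatorname{sing\,supp}W\cap(0,\infty)\big),
\]
and $\ell$ is determined by the spectrum.
\end{theorem}

\begin{remark}
The threshold $-1/2$ cannot be lowered, because a non-degenerate geodesic produces a multiple of $\delta(t-\ell)$ or of $\mathrm{p.v.}\,(t-\ell)^{-1}$ to leading order. The theorem says nothing about longer geodesics, higher dimensions, or non-convex domains. It gives a criterion for hearing vertices which does not involve the Euler characteristic (Corollary \ref{c:vertices}), but it does not remove the topological hypothesis of \cite{NRS} in general.
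\end{remark}

The proof has a geometric and an analytic ingredient. The geometric one is that a shortest closed geodesic on a surface is a critical point of the energy of one of only three kinds (Theorem \ref{t:class}). Its proof uses ideas from the study of short geodesics on spheres. The contraction of curves inside convex regions is due to Birkhoff and Croke \cite{Bir,Cro}, and the splitting of curves at self-intersections, with the use of figure eights, appears in \cite{CC,NR,Sab}. For convex drums we use a theorem of Bezdek and Bezdek \cite{BB} instead.

The analytic ingredient is a test for singularities under which the contributions of all three kinds, however degenerate, lie in one sector of the complex plane of opening less than $\pi$. They therefore cannot cancel. Positivity of the amplitude was used for single degenerate oscillatory integrals by Soga \cite{Sog}, and for wave traces in \cite{MM,HZ22,HKLV}. Here we must control a sum of such integrals with different dimensions and different Morse indices.

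The paper is organized as follows. The test for singularities is developed in \S\ref{s:prelim}. In \S\ref{s:heat} we follow Colin de Verdi\`ere \cite{CdV} in writing the heat trace at complex time as an integral over broken geodesics. In \S\ref{s:geod} we classify the shortest closed geodesics, which completes the proof for closed surfaces. Convex drums are treated in \S\ref{s:drum}, and \S\ref{s:app} contains the applications.

\section{Analytic preliminaries}\label{s:prelim}

We use the Fourier transform $\hat u(k)=\int u(\sigma)e^{ik\sigma}\,d\sigma$, under which $\pa_\sigma$ becomes $-ik$. Complex powers are principal values. We fix a smooth function $\chi(k)$ which vanishes for $k\leq1/2$ and equals $1$ for $k\geq1$.

\subsection{A test for singularities}
Fix $\sigma_0\in\R$. If $\hat u$ is a function of polynomial growth and $\alpha\in\R$, define
\[
J_\alpha u(\zeta)=\int_1^\infty(-ik)^\alpha e^{ik(\zeta-\sigma_0)}\,\hat u(k)\,\frac{dk}{k},\qquad\im\zeta>0.
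\]

\begin{lemma}\label{l:test}
If $u\in H^s$ near $\sigma_0$ and $\alpha<s+1/2$, then $J_\alpha u(\zeta)$ is bounded as $\zeta\to0$.
\end{lemma}

\begin{proof}
The Fourier multipliers $2\pi\chi(k)(-ik)^\alpha k^{-1}e^{-k\im\zeta}$ form a bounded family of symbols of order $\alpha-1$. By pseudolocality they map $u$ to a family which is bounded in $H^{s+1-\alpha}$ near $\sigma_0$. Since $s+1-\alpha>1/2$, this family is uniformly bounded near $\sigma_0$. Its value at $\sigma_0-\re\zeta$ is $J_\alpha u(\zeta)+O(1)$.
\end{proof}

\subsection{Degenerate oscillatory integrals}
Let $X$ be a manifold of dimension $D$ with a smooth positive measure $dx$, and let $E:X\to\R$ be smooth. Suppose that
\[
\mathcal C=\{x\in X:\ E(x)=\sigma_0,\ dE(x)=0\}
\]
is compact and non-empty. A \emph{positive amplitude} is a classical symbol $a(x,k)\sim\sum_{j\geq0}a_j(x)k^{-j}$, defined for $x$ near $\mathcal C$, with $a_0>0$. A \emph{cutoff} is a smooth function $b$ which equals $1$ near $\mathcal C$ and has compact support in the domain of $a$.

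\begin{definition}\label{d:split}
A \emph{splitting} at a point of $\mathcal C$ is a system of coordinates $(v,y)\in\R^{D-d}\times\R^d$, centered at that point, in which
\[
E=\sigma_0-v_1^2-\dots-v_\iota^2+v_{\iota+1}^2+\dots+v_{D-d}^2+\varphi(y).
\]
We say that the point is
\begin{enumerate}
\item a \emph{minimum} if there is a splitting with $d=D$, $\iota=0$, and $\varphi\geq0$;
\item a \emph{pass} if there is a splitting with $d=D-1$, $\iota=1$, and $\varphi\geq0$;
\item \emph{stable} if there is a splitting with $d=2$ and $\iota=0$.
\end{enumerate}
\end{definition}

No non-degeneracy is required of $\varphi$, and in the third case $\varphi$ may change sign.

\begin{proposition}\label{p:osc}
Let $a$ be a positive amplitude, and let $2\alpha\notin\Z$. Suppose that each point of $\mathcal C$ is given a splitting with $r:=\alpha+d/2>0$. Then there are a cutoff $b$, finitely many of these splittings, indexed by $\beta$, and measures $\mu_\beta$ on $\R^{d_\beta}$ with the following properties. Each $\mu_\beta$ has a continuous non-negative density of compact support which is positive at $y=0$. If
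\begin{equation}\label{e:osc}
\hat u(k)=(-ik)^{D/2}\int_Xe^{ikE(x)}\,b(x)\,a(x,k)\,dx\qquad\text{for }k\geq1,
\end{equation}
then for every $\eta>0$ there is a constant $C_\eta$ such that
\begin{equation}\label{e:main}
\Big|J_\alpha u(\zeta)-\sum_\beta\int(-i)^{\iota_\beta}(\varphi_\beta+\zeta)^{-r_\beta}\,d\mu_\beta\Big|\leq\eta A(\zeta)+C_\eta
\end{equation}
for $\im\zeta>0$, where $A(\zeta)=\sum_\beta\int|\varphi_\beta+\zeta|^{-r_\beta}\,d\mu_\beta$.
\end{proposition}

\begin{proof}
Choose finitely many of the charts, and smooth functions $0\leq c_\beta\leq1$ compactly supported in them and equal to $1$ at their centers, so that the sets $\{c_\beta>0\}$ cover $\mathcal C$. Fix an integer $n\geq2\max r_\beta$. Let $G$ be a smooth positive function on $X$ which equals $\sum c_\beta^n$ near $\mathcal C$, and set $b=\sum c_\beta^n/G$.

We treat each term of this sum separately, drop the index $\beta$, and absorb $1/G$ and the Jacobian of the chart into $a$. In the method of stationary phase, a positive square contributes the factor $\pi^{1/2}(-ik)^{-1/2}$, and a negative square contributes $-i$ times this factor. Applying the method in the variables $v$ only \cite[\S7.7]{Hor}, we find that the term in question of $(-ik)^\alpha\hat u(k)$ is
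\[
(-i)^\iota\sum_{0\leq j<r}(-ik)^{r-j}\int e^{ik\varphi(y)}g_j(y)\,dy+O\big(k^{r-\lceil r\rceil}\big).
\]
Here $g_0=\pi^{(D-d)/2}c^na_0$, with $c$ and $a_0$ evaluated at $(0,y)$. The function $g_j$ involves at most $2j$ derivatives of $c^n$, so $|g_j|\leq Cc^{n-2j}$. Put $d\mu=g_0\,dy$.

As $r$ is not an integer, the remainder contributes $O(1)$ to $J_\alpha u$. For $\im\xi>0$ and $j<r$ we have, uniformly in $\xi$,
\[
\int_1^\infty(-ik)^{r-j}e^{ik\xi}\,\frac{dk}k=\Gamma(r-j)\,\xi^{j-r}+O(1).
\]
With $\xi=\varphi(y)+\zeta$, the term $j=0$ gives the main term of \eqref{e:main}, once $\Gamma(r)$ is absorbed into $\mu$. The terms with $1\leq j<r$ are controlled by the inequality
\[
c^{n-2j}|\xi|^{j-r}\leq\eta\,c^n|\xi|^{-r}+\eta^{-r},\qquad0<\eta<1.
\]
Indeed, if $|\xi|\leq\eta c^2$, then the left side is at most the first term on the right. Otherwise it is at most $\eta^{j-r}c^{n-2r}\leq\eta^{-r}$.
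\end{proof}

\subsection{The sector}\label{ss:sector}
We shall let $\zeta\to0$ along a ray $\arg\zeta=\delta$, where $0<\delta<\pi$ and $\delta\max r_\beta\leq\pi/4$. The argument of $\varphi+\zeta$ always lies in $(0,\pi)$, and it lies in $(0,\delta]$ when $\varphi\geq0$. Hence the argument of the integrand $(-i)^\iota(\varphi+\zeta)^{-r}$ lies in
\begin{equation}\label{e:args}
\begin{cases}
[-\pi/4,\,0]&\text{at a minimum},\\
[-3\pi/4,\,-\pi/2]&\text{at a pass},\\
[-3\pi/4,\,0]&\text{at a stable point, provided }\alpha\leq-1/4.
\end{cases}
\end{equation}
If all the integrands lie in one sector of opening $3\pi/4$, then the sum in \eqref{e:main} has modulus at least $\cos(3\pi/8)A(\zeta)$. Taking $\eta$ small, we obtain
\begin{equation}\label{e:lower}
|J_\alpha u(\zeta)|\geq\tfrac13A(\zeta)-C.
\end{equation}
Finally, Fatou's lemma shows that $A(\zeta)\to\infty$ as soon as $\int|\varphi_\beta|^{-r_\beta}\,d\mu_\beta=\infty$ for some $\beta$.

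\section{The heat trace at complex time}\label{s:heat}

In this section and the next, $M$ is a closed surface. We fix $\rho>0$ so small that $2\rho$ is less than the injectivity radius, and that any two points in a ball of radius $\rho$ are joined by exactly one geodesic segment within that ball.

\subsection{Broken geodesics}
For an integer $p\geq2$, with indices taken mod $p$, put
\[
E(x)=p\sum_{i=1}^p\operatorname{dist}(x_i,x_{i+1})^2,\qquad X=\{x\in M^p:\ E(x)<p\rho^2\}.
\]
A point $x\in X$ defines a broken geodesic $c_x:\R/\Z\to M$ with $c_x(i/p)=x_i$. Its energy is $E(x)$, so its length is at most $E(x)^{1/2}$. We recall the following facts, which are proved for loops exactly as for paths in \cite[\S\S15--16]{Mil}. The function $E$ is smooth on $X$. Its critical points with $E=T^2>0$ correspond to the closed geodesics of length $T$. At such a point, the Hessian of $E$ is a positive multiple of the index form restricted to broken Jacobi fields, and its kernel consists of the periodic Jacobi fields.

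\subsection{The trace formula}
Consider the heat trace at time $1/(4z)$,
\[
Z(z)=\Tr e^{-\Delta/(4z)}=\Big(\frac z\pi\Big)^{1/2}\int_\R e^{-zt^2}\,W(t)\,dt,\qquad\re z\geq1.
\]
It is the Laplace transform of the distribution $\Theta=\pi^{-1/2}\pa_\sigma^{1/2}V$ supported in $[0,\infty)$, where $V$ is the pushforward of $W$ under $t\mapsto\sigma=t^2$. The half derivative is pseudolocal and has order $1/2$. Therefore, for $T>0$,
\begin{equation}\label{e:transfer}
W\in H^s\text{ near }T\quad\Longrightarrow\quad\Theta\in H^{s-1/2}\text{ near }T^2.
\end{equation}
The next formula goes back to \cite{CdV}. We include a proof.

\begin{proposition}\label{p:cdv}
There are smooth functions $U_0,\dots,U_p$ on $M^p$, with $U_0>0$ on $X$, such that
\[
\Theta-\sum_{j=0}^p\pa_\sigma^{\,p-j}E_*(U_j\,dx)
\]
is a locally bounded function on $(-\infty,p\rho^2)$. Here $E_*$ denotes the pushforward of measures.
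\end{proposition}

\begin{proof}
We use the Minakshisundaram--Pleijel parametrix \cite{BGM},
\[
H(t,x,y)=\psi(d)\,\frac{e^{-d^2/(4t)}}{4\pi t}\sum_{j=0}^{p+1}u_j(x,y)\,t^j,\qquad d=\operatorname{dist}(x,y).
\]
Here $u_0>0$, and $\psi$ is smooth, equal to $1$ on $[0,\rho]$ and to $0$ on $[2\rho,\infty)$. By the transport equations, $(\pa_t+\Delta_x)H=R_1+R_2$, where $R_1=\psi\,(4\pi)^{-1}t^pe^{-d^2/(4t)}\Delta_xu_{p+1}$ and $R_2$ collects the terms containing derivatives of $\psi$. For $t=1/(4z)$ with $\re z\geq1$, we have, uniformly in $x$ and $y$,
\[
H=O(|z|),\qquad R_1=O(|z|^{-p}),\qquad R_2=O\big(|z|^2e^{-\rho^2\re z}\big).
\]
Duhamel's formula gives
\[
e^{-t\Delta}=H(t)-S_1(t)-S_2(t),\qquad S_i(t)=t\int_0^1e^{-(1-\tau)t\Delta}R_i(\tau t)\,d\tau,
\]
first for real $z$ and then, by analytic continuation, for $\re z\geq1$. Since $\re t>0$, the operators $e^{-(1-\tau)t\Delta}$ are contractions on $L^2$. Thus, in the Hilbert--Schmidt norm,
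\[
\|S_1\|=O(|z|^{-p-1}),\qquad\|S_2\|=O\big(|z|\,e^{-\rho^2\re z}\big).
\]

Now replace $z$ by $pz$, raise to the $p$th power, and take the trace. We obtain
\[
Z(z)=\Tr H\Big(\frac1{4pz}\Big)^p+G_1(z)+G_2(z),
\]
where $G_2$ collects the products containing $S_2$, and $G_1$ the remaining products containing $S_1$. Both are holomorphic. As $G_1=O(|z|^{-2})$, it is the Laplace transform of a continuous function. As $G_2=O(|z|^pe^{-p\rho^2\re z})$, it is the Laplace transform of a distribution supported in $[p\rho^2,\infty)$. The first term is a finite sum
\[
\sum_{j\geq0}z^{p-j}\int_{M^p}e^{-zE(x)}\,U_j(x)\,dx,
\]
with $U_0=(p/\pi)^p\prod_iu_0(x_i,x_{i+1})$ on $X$. Its terms with $j>p$ are Laplace transforms of locally bounded functions, and the others give the stated sum.
\end{proof}

\subsection{A criterion for non-cancellation}

\begin{theorem}\label{t:criterion}
Let $T$ be the length of a closed geodesic, and let $p\rho^2>T^2$. Suppose that every critical point of $E$ with $E=T^2$ is a minimum, a pass, or stable. Then there is no $s>-1/2$ for which $W\in H^s$ near $T$.
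\end{theorem}

\begin{proof}
Suppose that there is such an $s$. We may assume that $s<0$. Choose $\alpha$ with
\[
-1/2<\alpha<\min(s,-1/4).
\]
We apply Proposition \ref{p:osc} with $D=2p$, $\sigma_0=T^2$, and $a=\sum_{j=0}^pU_j(-ik)^{-j}$. All the splittings have $d\geq2$, so $r>0$. Let $b$ be the resulting cutoff. The distribution
\[
u=\sum_{j=0}^p\pa_\sigma^{\,p-j}E_*(b\,U_j\,dx)
\]
has compact support and satisfies \eqref{e:osc}. The measures $E_*((1-b)U_j\,dx)$ are smooth near $T^2$, because $1-b$ vanishes near all the critical points of that level. By Proposition \ref{p:cdv} and \eqref{e:transfer}, $u\in H^{s-1/2}$ near $T^2$. Hence $J_\alpha u(\zeta)$ is bounded as $\zeta\to0$, by Lemma \ref{l:test}.

On the other hand, \eqref{e:args} shows that \eqref{e:lower} holds. Consider any one of the splittings. Shifting the parameter of the geodesic at its center gives a regular curve of critical points. This curve lies in $\{v=0\}$, and $\varphi$ vanishes to second order along it. Integrating in cylindrical coordinates about the curve, we get, for some $c,\eps>0$,
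\[
\int|\varphi|^{-r}\,d\mu\geq c\int_0^\eps\tau^{d-2-2r}\,d\tau=c\int_0^\eps\tau^{-2-2\alpha}\,d\tau=\infty.
\]
So $A(\zeta)\to\infty$, which contradicts \eqref{e:lower}.
\end{proof}

\section{The shortest closed geodesics on a surface}\label{s:geod}

By the Poisson relation and Theorem \ref{t:criterion}, the following result implies Theorem \ref{t:main} for closed surfaces.

\begin{theorem}\label{t:class}
Let $p\rho^2>\ell^2$. Then every critical point of $E$ with $E=\ell^2$ is a minimum, a pass, or stable.
\end{theorem}

Let $N$ be the universal cover of $M$, with the lifted metric. It is diffeomorphic to the sphere or to the plane, and it has no closed geodesic shorter than $\ell$.

\subsection{Short curves}
A \emph{figure eight} is a pair of loops with a common base point. A rectifiable loop or figure eight is \emph{short} if its total length is less than $\ell$. A homotopy through short loops or short figure eights is called short, and a \emph{contraction} is a homotopy to a constant map.

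An arc $c:[t_0,t_1]\to N$ which stays within distance $\rho$ of $c(t_0)$ can be deformed to its chord without increasing its length: at time $\tau$, replace $c|_{[t_0,\tau]}$ by the minimizing segment with the same endpoints. We call this the \emph{chord homotopy}, and we use it in $M$ as well.

\begin{lemma}\label{l:contract}
Every short loop and every short figure eight, in $M$ or in $N$, has a short contraction.
\end{lemma}

\begin{proof}
Since homotopies lift, we may work in $M$. Let $m<\ell$ be the infimum of the length over the short homotopy class, and take a minimizing sequence, with constant speed on each loop. By chord homotopies we may replace each loop by an inscribed polygon with a fixed number of sides, each shorter than $\rho$. After passing to a subsequence, the vertices converge. The length of a polygon is continuous in its vertices, so the limit lies in the same class and has length $m$.

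No small deformation shortens the limit. Hence each of its non-constant loops is a geodesic loop, and the outgoing unit tangent vectors at the base point sum to zero. If there is one non-constant loop, it is a closed geodesic. If there are two, we use the fact that four unit vectors in a plane with sum zero form two opposite pairs. The two loops then make up one or two closed geodesics. Both cases contradict $m<\ell$, so the limit is constant.
\end{proof}

\begin{lemma}\label{l:avoid}
Let $\gamma$ be a closed geodesic in $N$. Every short loop in $N\setminus\gamma$ has a short contraction in $N\setminus\gamma$.
\end{lemma}

\begin{proof}
We first show that if an arc of length less than $\rho$ avoids $\gamma$, then so does its chord. Let $B$ be the ball of radius $\rho$ about the initial point. Then $\gamma\cap B$ is a union of geodesic segments, each of which separates $B$. If the chord met one of them, it would do so transversally and exactly once. Its endpoints would then be separated in $B$ by that segment, which is impossible since the arc joins them. Thus chord homotopies of such arcs avoid $\gamma$.

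Let $m<\ell$ be the infimum of the lengths of the loops that can be reached by short homotopies in $N\setminus\gamma$. Take a minimizing sequence $c_n:\R/\Z\to N$ of constant speed. For every $t$ and every $0<h<\rho/\ell$ we have
\[
\operatorname{dist}\big(c_n(t),c_n(t+h)\big)\longrightarrow mh,
\]
since otherwise a chord homotopy would reduce the length below $m$. A subsequence of the projections to $M$ converges uniformly, and if $m>0$ the limit is a closed geodesic of length $m$. So $m=0$. We can therefore reach a loop shorter than $\rho$, and one more chord homotopy contracts it.
\end{proof}

\subsection{The inside of a short loop}
We use Birkhoff's min-max theorem \cite{Bir,Cro} in the following form: if $N$ is a sphere, and a map $S^2\to N$ of non-zero degree sends each circle of latitude to a loop of length less than $T$, then $N$ has a closed geodesic of length less than $T$.

Let $c$ be a short loop in $N$, and let $q\notin c$. A short contraction of $c$ is a map of a disk into $N$, and we let $I_c(q)\in\Z/2$ be its degree at $q$. This does not depend on the contraction. Indeed, two short contractions glue to a map $S^2\to N$ which has degree zero, trivially if $N$ is a plane and by Birkhoff's theorem if $N$ is a sphere. We record three properties.
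\begin{enumerate}
\item[(I1)] $I_c(q)$ is unchanged by short homotopies which avoid $q$.
\item[(I2)] $I_c(q)+I_c(q')$ is the mod $2$ intersection number of $c$ with a path from $q$ to $q'$.
\item[(I3)] If $(c_1,c_2)$ is a short figure eight, then $I_{c_1c_2}=I_{c_1c_2^{-1}}=I_{c_1}+I_{c_2}$.
\end{enumerate}
The first two are general properties of the degree. For the third, a short contraction of the figure eight, which exists by Lemma \ref{l:contract}, gives short contractions of all four loops at once.

\begin{lemma}\label{l:corner}
Let $c$ be a closed geodesic polygon in $N$ of length at most $\ell$ with at least one corner, and let $q\notin c$. Then $I_{c'}(q)$ takes the same value for all short loops $c'$ which are sufficiently close to $c$ in the uniform topology.
\end{lemma}

\begin{proof}
Subdivide $c$ into geodesic edges with lengths in $(0,\rho/2)$. Chord homotopies, which stay close to $c$, deform $c'$ to a short polygon whose vertices are close to those of $c$. Near $c$, the length is a smooth function of the vertices, and its differential is non-zero because of the corner. The short polygons in a suitable small neighborhood of $c$ therefore form a connected set. Now apply (I1).
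\end{proof}

Such loops $c'$ exist, since we may cut a corner. We denote the common value by $I_c(q)$.

\subsection{Self-intersections}

\begin{proposition}\label{p:simple}
Let $\gamma$ be a closed geodesic of length $\ell$ in $N$ which is a uniform limit of short loops. Then $\gamma$ is simple.
\end{proposition}

\begin{proof}
Suppose that it is not. Since $\gamma$ is not an iterate of a shorter closed geodesic, its self-intersections are transversal. Its image is thus a finite graph whose vertices have even degree at least four, and $\gamma$ traverses each edge once. Color the components of $N\setminus\gamma$ black and white according to the mod $2$ degree of some disk spanning $\gamma$. The color changes across each edge. Fix a black point $q_b$ and a white point $q_w$ just on either side of one edge.

A \emph{pairing} $P$ is a partition into pairs of the half-edges at each vertex. It decomposes the graph into closed polygons of total length $\ell$. We consider only pairings in which some pair is not straight. Then each of the polygons has a corner, because a polygon without one would be all of $\gamma$. Let $I_P$ be the sum of $I_c$ over these polygons. By (I2),
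\begin{equation}\label{e:jump}
I_P(q_b)+I_P(q_w)=1.
\end{equation}

Let $P_b$ pair the two sides of each black sector at each vertex, and define $P_w$ likewise. All sectors have angles less than $\pi$. Take a polygon of $P_b$, cut one of its corners, and push the result very slightly to its black side. This gives an arbitrarily close short loop inside a black component. By Lemma \ref{l:avoid}, that loop has a short contraction inside the same component. Hence $I_{P_b}(q_w)=0$, and in the same way $I_{P_w}(q_b)=0$. In view of \eqref{e:jump}, we shall have a contradiction once we prove that $I_{P_b}=I_{P_w}$.

A \emph{switch} replaces two pairs at one vertex by two other pairs of the same four half-edges. Cutting the polygons open at these two pairs produces a figure eight $(c_1,c_2)$. The three ways of pairing its four ends give the two polygons $c_1$ and $c_2$, the single polygon $c_1c_2$, or the single polygon $c_1c_2^{-1}$. By (I3) and Lemma \ref{l:corner}, the switch preserves $I_P$, provided $(c_1,c_2)$ is a limit of short figure eights. This is the case whenever some pair not involved in the switch forms a corner. If that corner lies on $c_1$ or $c_2$, we can cut it. If it lies on another polygon, then $(c_1,c_2)$ is already short.

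We pass from $P_b$ to $P_w$ one vertex at a time. At a vertex of degree $2n$, number the half-edges cyclically so that the black pairs are $\{1,2\},\dots,\{2n-1,2n\}$. For $j=1,\dots,n-1$, perform the switch
\[
\{1,2j\},\ \{2j+1,2j+2\}\quad\longrightarrow\quad\{2j,2j+1\},\ \{1,2j+2\}.
\]
This ends with the white pairs. Each of these switches leaves some pair of adjacent half-edges untouched, and so preserves $I_P$, unless the graph has just one vertex and $n=2$.

In this last case, $\gamma$ has a single transversal double point, and $(c_1,c_2)$ is $\gamma$ cut at that point. A transversal crossing persists under uniformly small perturbations. The short loops which converge to $\gamma$ therefore give short figure eights converging to $(c_1,c_2)$. So the switch preserves $I_P$ in this case too.
\end{proof}

\subsection{Proof of Theorem \ref{t:class}}
Let $x$ be a critical point with $E(x)=\ell^2$ which is not a minimum, and let $\gamma=c_x$. Then $\gamma$ is a uniform limit of short loops. These are contractible by Lemma \ref{l:contract}, and hence so is $\gamma$. We lift $\gamma$ and the nearby loops to $N$. By Proposition \ref{p:simple}, the lift, still called $\gamma$, is simple.

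Let $\mathbf n$ be a unit normal field along $\gamma$, let $K$ be the Gauss curvature, and let primes denote derivatives in arc length. The index form is the direct sum of a tangential part, which is non-negative with a one-dimensional kernel, and the normal part
\[
\mathcal I(f)=\int_\gamma\big(f'^2-Kf^2\big),
\]
defined on periodic functions $f$. The lowest eigenvalue of $\mathcal I$ is simple, and it has a positive eigenfunction $f_0$.

Suppose first that this eigenvalue is non-negative. Then the Hessian of $E$ at $x$ is non-negative, with a kernel of dimension at most two. It is thus positive definite on a subspace of codimension two. By the Morse lemma with parameters, $x$ is stable.

Suppose now that the eigenvalue is negative. Consider the curve $x(\tau)$ in $X$ given by
\[
x_i(\tau)=\exp_{x_i}\big(\tau f_0\mathbf n\big).
\]
Its velocity at $\tau=0$ is the broken Jacobi field $f_1\mathbf n$ which agrees with $f_0\mathbf n$ at the points $x_i$. There are no conjugate points on the segment between consecutive points $x_i$, and this has two consequences. First, $\mathcal I(f_1)\leq\mathcal I(f_0)<0$ by the index lemma. Second, $f_1>0$, since on each segment $f_1$ is positive at both ends and has at most one zero, which would be simple.

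Choose coordinates $(\tau,y)$ centered at $x$ in which this curve is the $\tau$-axis. If $\tau_0>0$ is small, and $y$ is then restricted to a small neighborhood of $0$, the following hold.
\begin{itemize}
\item For $|\tau|\leq\tau_0$ we have $\pa_\tau^2E<0$, and the loops $c_{(\tau,y)}$ lie in a tubular annulus about $\gamma$ and go around it once.
\item The loops $c_\pm=c_{(\pm\tau_0,y)}$ are short and disjoint from $\gamma$, and they lie on opposite sides of $\gamma$.
\end{itemize}
The Morse lemma with parameters gives a coordinate $v$, in place of $\tau$, such that near $x$
\[
E=\ell^2-v^2+\varphi(y),\qquad\varphi(y)=\max_{|\tau|\leq\tau_0}E(\tau,y)-\ell^2.
\]
Suppose that $\varphi(y)<0$ for some such $y$. Then $\tau\mapsto c_{(\tau,y)}$ is a short homotopy from $c_-$ to $c_+$ within the annulus. It has odd degree at a point $q\in\gamma$, so $I_{c_-}(q)\neq I_{c_+}(q)$. However, both numbers vanish by Lemma \ref{l:avoid}. Hence $\varphi\geq0$, and $x$ is a pass. \qed

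\section{The wave trace on a convex drum}\label{s:drum}

Let $\Omega$ be a convex drum, and let $w$ be its width, that is, the least distance between two parallel tangent lines. The closed billiard trajectories with $m$ reflections are the critical points of
\[
P_m(q_1,\dots,q_m)=\sum_{i=1}^m|q_i-q_{i+1}|,\qquad q_i\in\pa\Omega,\quad q_i\neq q_{i+1}.
\]
A chord realizing the width gives such a trajectory, so $\ell\leq2w<|\pa\Omega|$. By the Poisson relation, $W$ is smooth on $(0,\ell)$.

Let $\mathcal C_m$ be the set of critical points of $P_m$ with $P_m=\ell$. It is compact. Indeed, a very short chord is nearly tangent to the boundary, and this forces all $m$ chords of the trajectory to be short.

\subsection{The shortest billiard trajectories}
We use the following theorem of Bezdek and Bezdek \cite{BB}; see also \cite{ABKP}. \emph{Shortest closed billiard trajectories in $\Omega$ exist, and each has two or three reflections. Moreover, $\ell$ is the least length of a closed polygon which cannot be translated into the interior of $\Omega$.}

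\begin{lemma}\label{l:billiard}
Every point of $\mathcal C_3$ is a minimum of $P_3$, and every point of $\mathcal C_2$ is a pass of $P_2$.
\end{lemma}

\begin{proof}
At a point of $\mathcal C_3$, the inward normals bisect the angles of a non-degenerate triangle. They therefore span $\R^2$ positively, and this remains true for nearby inscribed triangles. For such a triangle, every vector has non-negative inner product with the outward normal at some vertex. So the triangle cannot be translated into the interior, and its perimeter is at least $\ell$.

Near a point of $\mathcal C_2$, describe a chord by its direction $y$ and its signed distance $\tau$ from the origin. Since the curvature is positive, $\pa_\tau^2P_2<0$. Hence $P_2=\ell-v^2+\varphi(y)$, where $\ell+\varphi(y)$ is twice the length of the longest chord in the direction $y$. The tangents at the ends of that chord are parallel, so its length is at least $w$. Thus $\varphi\geq2w-\ell\geq0$.
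\end{proof}

\subsection{The trace formula}
The next statement is a form of the trace formula of Guillemin and Melrose \cite{GM}. We derive it so as to have the signs, and to show that non-degeneracy is not used. Put $\epsilon=-1$ for the Dirichlet condition and $\epsilon=1$ for the Robin condition. Let $W_+$ be the distribution with Fourier transform $\chi\widehat W$.

\begin{proposition}\label{p:drum}
For $m=2,3$ there are positive amplitudes $a_m$ near $\mathcal C_m$ with the following property. If $b_m$ are cutoffs and
\[
\hat u_m(k)=\chi(k)\,(-ik)^{m/2}\int_{(\pa\Omega)^m}e^{ikP_m(q)}\,b_m(q)\,a_m(q,k)\,dq,
\]
then $W_+-u_2-\epsilon u_3$ is smooth near $\ell$. If $\mathcal C_m$ is empty, we take $u_m=0$.
\end{proposition}

\begin{proof}
Place the origin inside $\Omega$, so that $h=x\cdot\nu>0$ on $\pa\Omega$. Let $\phi_j$ be real orthonormal eigenfunctions, with eigenvalues $k_j^2$. Rellich's identity reads
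\[
2k_j^2=\int_{\pa\Omega}h\big(k_j^2\phi_j^2-|\nabla\phi_j|^2\big)+2(\pa_\nu\phi_j)(x\cdot\nabla\phi_j).
\]
Let $g_j$ be the boundary value of $\pa_\nu\phi_j$ in the Dirichlet case, and of $\phi_j$ in the Robin case. The identity becomes $2k_j^2=\int_{\pa\Omega}g_j\,Qg_j$, where
\[
Q=h\quad\text{(Dirichlet)},\qquad Q=k_j^2h+\pa_qh\pa_q+h_0\quad\text{(Robin)}.
\]
Here $\pa_q$ is the derivative in arc length, and $h_0$ is a smooth function.

Consider the solution $u$ of the wave equation which vanishes for $t\ll0$ and has prescribed boundary data, namely $u$ in the Dirichlet case and $\pa_\nu u+\kappa u$ in the Robin case. Let $\Lambda$ map these data to the boundary value of $\pa_\nu u$ or of $u$, respectively. By Green's formula, the kernel of $\Lambda$ for $t>0$ is
\[
\Lambda(t,q,q')=\epsilon\sum_j\frac{\sin tk_j}{k_j}\,g_j(q)\,g_j(q').
\]
Replacing $k_j^2$ by $-\pa_t^2$ in $Q$, we conclude that
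\begin{equation}\label{e:rellich}
-2\epsilon\,W'(t)=\int_{\pa\Omega}(Q\Lambda)(t,q,q)\,dq,\qquad t>0.
\end{equation}

We now use two standard facts \cite{AM,MS,GM,PS}; see \cite{HZ12} for their formulation on the boundary. First, for $t>0$ the wave front set of $\Lambda$ consists of pairs of covectors joined by a billiard trajectory or a gliding ray of length $t$. Second, microlocally near a trajectory which meets the boundary transversally, $\Lambda$ is given by geometric optics. By the first fact, only a microlocal neighborhood of the closed trajectories of length $\ell$ contributes to the singularities of \eqref{e:rellich} near $\ell$. These trajectories are transversal and have $m=2$ or $m=3$ chords.

We carry out the geometric optics with time dependence $e^{-ikt}$, as $k\to+\infty$. Let $\theta$ denote the angle between a ray and the normal. To leading order, a wave which leaves the boundary with boundary value $g$ is twice the double layer potential of $g$. By the asymptotics of the Hankel function, it arrives at the other end of the chord with boundary value $Fg$, where
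\[
F(q,q')=(-ik)^{1/2}e^{ik|q-q'|}f(q,q',k),\qquad f=\frac{\cos\theta'}{(2\pi|q-q'|)^{1/2}}+O(k^{-1}),
\]
and $f$ is a classical symbol. To leading order, $\pa_\nu$ acts as $-ik\cos\theta$ on departing waves and as $ik\cos\theta$ on arriving waves. Hence reflection is a pseudodifferential operator with principal symbol $\epsilon$. The part of $\Lambda$ carried by $m$ chords is therefore, to leading order,
\[
-2ik\cos\theta\,(-F)^m\quad\text{(Dirichlet)},\qquad2F^m(-ik\cos\theta)^{-1}\quad\text{(Robin)}.
\]
The omitted terms are pseudodifferential factors, which change only the lower order coefficients of the amplitudes.

In the Robin case, $Q$ has principal symbol $k^2h\cos^2\theta$. So in both cases \eqref{e:rellich} shows that the contribution to $\widehat W$ is $\epsilon^m(-ik)^{m/2}\int e^{ikP_m}a_m\,dq$, localized near $\mathcal C_m$. The leading coefficient of $a_m$ is a product of $h$, powers of cosines, and the leading coefficients of the factors $f$, so it is positive. Finally, changing the localization adds an integral whose amplitude vanishes near $\mathcal C_m$, and this contributes a function which is smooth near $\ell$.
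\end{proof}

\subsection{Proof of Theorem \ref{t:main} for convex drums}
Suppose that $W\in H^s$ near $\ell$, with $-1/2<s<0$, and choose $0<\alpha<s+1/2$. Apply Proposition \ref{p:osc} to $P_2$ and to $P_3$, with $\sigma_0=\ell$ and the splittings of Lemma \ref{l:billiard}. Use the resulting cutoffs in Proposition \ref{p:drum}, and set $u=u_2+\epsilon u_3$. By pseudolocality, $u\in H^s$ near $\ell$. So $J_\alpha u(\zeta)$ is bounded as $\zeta\to0$, by Lemma \ref{l:test}.

By \eqref{e:args}, the integrands coming from $u_2$ have arguments in $[-3\pi/4,-\pi/2]$. Those coming from $\epsilon u_3$ have arguments in $[-\pi/4,0]$ if $\epsilon=1$, and in $[-5\pi/4,-\pi]$ if $\epsilon=-1$. In either case they all lie in one sector of opening $3\pi/4$. Thus \eqref{e:lower} holds, with $A$ summed over both values of $m$. In any of the splittings we have $|\varphi(y)|\leq C|y|^2$, so
\[
\int|\varphi|^{-r}\,d\mu\geq c\int_0^\eps\tau^{d-1-2r}\,d\tau=c\int_0^\eps\tau^{-1-2\alpha}\,d\tau=\infty.
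\]
Hence $J_\alpha u$ is unbounded, which is a contradiction. \qed

\section{Lengths and widths as spectral invariants}\label{s:app}

We conclude with some consequences. The \emph{Birkhoff width} of a Riemannian sphere $M$ is the infimum, over maps $S^2\to M$ of non-zero degree, of the supremum of the lengths of the images of the circles of latitude.

\begin{theorem}
Isospectral spheres of positive curvature have the same Birkhoff width.
\end{theorem}

\begin{proof}
It suffices to know that the width equals $\ell$. This is due to Calabi and Cao \cite{CC}, and it can also be read off from \S\ref{s:geod}. The width is at least $\ell$ by Birkhoff's theorem. Since $\mathcal I(1)<0$, a shortest closed geodesic falls under the last case in the proof of Theorem \ref{t:class}. The loops $c_{(\tau,0)}$, together with the contractions of $c_\pm$ given by Lemma \ref{l:avoid}, have length at most $\ell$ and form a map of odd degree.
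\end{proof}

\begin{theorem}
Let $\Omega$ and $\Omega'$ be isospectral convex drums.
\begin{enumerate}
\item If $\Omega$ has constant width $w$, then so does $\Omega'$.
\item If both are centrally symmetric, then they have the same width and the same inradius.
\end{enumerate}
\end{theorem}

\begin{proof}
In a planar body of constant width $w$, the shortest closed billiard trajectories have length $2w$ \cite{Bal}. By Theorem \ref{t:main}, the width $w'$ of $\Omega'$ satisfies $2w'\geq\ell(\Omega')=2w$. The perimeters agree by the heat trace expansion \cite{NRS}, so by Cauchy's formula the mean width of $\Omega'$ is $w$. The least width of $\Omega'$ is thus at least its mean width, which proves (1).

For (2), let $R$ be the inradius of $\Omega$. The characterization in \cite{BB} shows that $\ell$ is monotone under inclusion, and for a disk of radius $R$ it equals $4R$. Hence $4R\leq\ell\leq2w$; see also \cite{Gho}. For a centrally symmetric domain $w=2R$, so both are determined by $\ell$.
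\end{proof}

The criterion of \S\ref{s:heat} is not restricted to the first length.

\begin{theorem}
On a closed surface without conjugate points, the positive singular support of $W$ is exactly the set of lengths of closed geodesics.
\end{theorem}

\begin{proof}
Let $\gamma$ be a closed geodesic of length $T$. It lifts to a minimizing line, which a deck transformation $g$ translates by $T$. For every point $q$ of the universal cover,
\[
\operatorname{dist}(q,gq)\geq\lim_{n\to\infty}\frac1n\operatorname{dist}(q,g^nq)=T.
\]
So $\gamma$ minimizes length in its free homotopy class. Every critical point of $E$ is therefore a minimum, and Theorem \ref{t:criterion} applies.
\end{proof}

Finally, Theorem \ref{t:main} says that on a smooth surface the first singularity is never a weak one. This gives a way of hearing vertices which does not involve the Euler characteristic.

\begin{corollary}\label{c:vertices}
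Let $\Sigma$ be a surface with conical points, or a curvilinear polygonal domain in the sense of \cite{NRS}. Suppose that its wave trace has a first positive singularity $T$, and that it belongs to $H^s$ near $T$ for some $s>-1/2$. Then $\Sigma$ is not isospectral to any closed surface or to any convex drum.
\end{corollary}

Diffraction is the natural source of such singularities. By the trace formula of Ford and Wunsch \cite{FW}, an isolated strictly diffractive closed geodesic on a surface, along which no conical points are conjugate, gains half a derivative at each conical point that it meets. We do not know whether a surface with vertices whose first singularity is stronger can be isospectral to a smooth surface.

\end{document}
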